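\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\GD}{\nabla\Delta^{-1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ts}{\tilde\sigma}

\begin{document}

\title{Time-dependent rescaling and the universal large time profile
of a finite mass of gas governed by the compressible Navier-Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large time behaviour of weak solutions with finite mass and
energy of the isentropic compressible Navier-Stokes system in $\R^d$, $d\ge3$,
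for all $\gamma>d/2$. No smallness, symmetry or regularity is assumed. The
density approaches in $L^1$ the uniform distribution on a ball whose radius is
an explicit multiple of $t^{1/(d\gamma)}$. Under the differential energy
inequality we also find the leading term of the energy, the asymptotic velocity
field and, for localized data, the optimal rate of convergence
$t^{-1/(d\gamma)}$. Convergence to a uniform disc is proved in the plane.
\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification.} 35B40, 35Q30, 76N10.

\section{Introduction}

A viscous isentropic gas filling $\R^d$ is described by the Navier-Stokes
system (NS)
\[
\partial_t\rho+\dv(\rho u)=0,
\]
\[
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla\rho^\gamma
=\mu\Delta u+(\mu+\lambda)\nabla\dv u .
\]
The viscosities are constants with $\mu>0$ and $\nu:=2\mu+\lambda>0$, and
$\gamma>d/2$. Except in Section 7, $d\ge3$. The mass $M=\int\rho\,dx>0$ is
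finite, so that there is vacuum at infinity. The energy is
\[
E(t)=\int\Bigl(\frac12\rho|u|^2+\frac{\rho^\gamma}{\gamma-1}\Bigr)dx .
\]
We ask how fast such a gas spreads and which shape it takes. The answer turns
out to depend on the data only through $M$: for large $t$ the gas fills a ball,
with the uniform density $(\nu/(\gamma t))^{1/\gamma}$.

\medskip
Let $2^*=2d/(d-2)$ and $D^{1,2}=\{f\in L^{2^*}:\nabla f\in L^2\}$. By a
\emph{weak solution} we mean a pair $(\rho,u)$ with the following properties.
\begin{description}
\item{(a)} $0\le\rho\in C([0,\infty);L^1)$, $u\in L^2(0,\infty;D^{1,2})$ and
$E\in L^\infty(0,\infty)$.
\item{(b)} (NS) holds in the sense of distributions, and so does
\[
\partial_tb(\rho)+\dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dv u=0
\]
for each $b\in C^1([0,\infty))$ whose derivative has compact support.
\end{description}
The mass is conserved because $\rho u\in L^\infty(0,\infty;L^1)$. We write
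$\rho_0=\rho(0)$. Weak solutions exist for all data of finite mass and energy by
the theory of Lions \cite{L}, extended to all $\gamma>d/2$ by Feireisl,
Novotn\'y and Petzeltov\'a \cite{FNP,F}. For the finer results we require the
energy inequality in the differential form used in \cite{FNP}:
\[
\frac{dE}{dt}+\mu\|\nabla u\|_2^2+(\mu+\lambda)\|\dv u\|_2^2\le0
\quad\mbox{in the sense of distributions.}\tag{EI}
\]
See Remark \ref{exist} about this condition. Constants denoted by $C$ may depend
on the parameters and on the solution, but never on time.

\medskip
The plan is the following. Section 2 derives the expected profile from a scaling
argument. In Section 3 we pass to expanding variables and estimate the inertial
terms. Section 4 constructs three Lyapunov functionals, which control in turn
the velocity, the values of the density and the shape of the gas. The main
results, Theorems \ref{main} and \ref{rate}, are drawn from them in Section 5.
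Section 6 proves convergence of the density for every weak solution, without
(EI), and Section 7 deals with $d=2$.

For weak solutions with large data, convergence to a static state, without a
rate, goes back to Feireisl and Petzeltov\'a \cite{FP}. In the present setting
that state is $\rho=0$. The closest quantitative result we know is due to Li and
Xin \cite{LX}. For classical solutions of small energy in dimensions $2$ and $3$
they prove $\|\rho^\gamma\|_p\le Ct^{-1+1/p}$, $1<p<\infty$, and
$\|\nabla u\|_2\le Ct^{-1/2}$. For the profile found below, these norms have the
smaller orders $t^{-1+1/(\gamma p)}$ and $t^{-1+1/(2\gamma)}$. The decay
$t^{-1/\gamma}$ of the density is known for the one-dimensional free boundary
problem \cite{O,LXY}. For (NS) in several dimensions we know of no earlier
identification of the profile, even for small smooth data.

Our method comes from Dolbeault and Rein \cite{DR}, who studied conservative
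models such as the Vlasov-Poisson system. They rescale space by a factor $R(t)$
so as to preserve the mass, take $R$ to solve an ordinary differential equation
dictated by the nonlinearity, and extract a Lyapunov functional from the energy
of the rescaled system. Viscous fluids are not considered in \cite{DR}. Related
rescalings were applied in \cite{CCH1,CCH2} to fluids whose viscosity vanishes
with the density, a regime in which inertia remains relevant.

Several other ingredients are borrowed. Testing the momentum equation with
$\GD b(\rho)$ is the effective viscous flux technique \cite{H,L,FNP}, and adding
the resulting term to the energy is a known device on bounded domains
\cite{FZZ}. Convergence to a ball for the first order model with Newtonian
repulsion is due to Bertozzi, Laurent and L\'eger \cite{BLL}; see also
\cite{SV}. Second moments are combined with symmetrization for patch problems in
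\cite{CKY,GPSY}. What we add is a Lyapunov functional which reduces (NS) to that
first order model, with errors so small that the optimal rate survives for weak
solutions of any size.

\section{Mass preserving scalings}

If $(\rho,u)$ solves (NS) and $\ell>0$, then
\[
\ell^d\rho(\ell^{d\gamma}t,\ell x),\qquad
\ell^{d\gamma-1}u(\ell^{d\gamma}t,\ell x)
\]
has the same mass. It solves (NS) with the inertial terms
$\partial_t(\rho u)+\dv(\rho u\otimes u)$ multiplied by $\ell^{-\kappa}$, where
\[
\kappa=d\gamma+d-2 .
\]
Note that $\kappa>4$ for $d\ge3$. Formally, inertia disappears as
$\ell\to\infty$, and the momentum equation becomes $\nu u=\GD\rho^\gamma$. Here
\[
\GD g=\frac1{d\,m}\,\frac{x}{|x|^d}*g,
\]
and $m$ is the volume of the unit ball $B$. This reduced system has the solution
\begin{equation}\label{profile}
\rho_\infty(t,x)=\bar\rho(t)\,\un_B\Bigl(\frac x{R(t)}\Bigr),\qquad
u_\infty(t,x)=\frac{\dot R}{R}\,\frac{x}{\max(1,|x|/R)^d},
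\end{equation}
provided that
\begin{equation}\label{ode}
\bar\rho=\frac{M}{mR^d},\qquad d\nu\,\frac{\dot R}R=\bar\rho^{\,\gamma}.
\end{equation}
The choice $R(0)=0$ gives a self-similar solution issued from a Dirac mass.
Following \cite{DR} we avoid this singularity by taking $R(0)=1$. Then
\[
R(t)=\Bigl(1+\frac\gamma\nu\Bigl(\frac Mm\Bigr)^\gamma t\Bigr)^{1/(d\gamma)},
\qquad
\bar\rho(t)\sim\Bigl(\frac{\nu}{\gamma t}\Bigr)^{1/\gamma}
\quad\mbox{as }t\to\infty .
\]

\section{The rescaled system}

Given a weak solution, define $\sigma$ and $w$ by
\[
\tau=\log R(t),\quad \xi=\frac x{R(t)},\quad
\rho=\bar\rho(t)\,\sigma(\tau,\xi),\quad u=\dot R(t)\,w(\tau,\xi).
\]
Then $\int\sigma=m$; from now on, unmarked integrals are over $\xi\in\R^d$. Put
\[
\eps(\tau)=\frac{\bar\rho R\dot R}{\nu}=\eps(0)e^{-\kappa\tau},\qquad
\cL=-\frac1\nu\bigl(\mu\Delta+(\mu+\lambda)\nabla\dv\bigr).
\]
By \eqref{ode} and $R\ddot R=(1-d\gamma)\dot R^2$, (NS) turns into (RNS)
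\[
\partial_\tau\sigma+\dv(\sigma(w-\xi))=0,
\]
\[
\eps\bigl[\partial_\tau(\sigma w)+\dv(\sigma w\otimes(w-\xi))
+(1-d\gamma)\sigma w\bigr]+d\,\nabla\sigma^\gamma+\cL w=0 .
\]
The profile \eqref{profile} becomes $\sigma=\un_B$,
$w=w_\infty:=d\,\GD\un_B$.

Call $b(\tau,s)$ \emph{admissible} if it is $C^1$, vanishes at $s=0$, and is
affine in $s$ for $s$ larger than some constant. Property (b) and the continuity
equation extend to such time-dependent functions, by approximation in $C^1$ with
finite sums of products. With $b$ and its partial derivatives $b_\tau,b_s$
evaluated at $(\tau,\sigma)$, this gives
\begin{equation}\label{ren}
(\partial_\tau-\xi\cdot\nabla)[b]+\dv(bw)
=b_\tau+(b-\sigma b_s)\dv w+d\,\sigma b_s,
\end{equation}
\begin{equation}\label{renint}
\frac d{d\tau}\int b=\int b_\tau-\int(\sigma b_s-b)(\dv w-d).
\end{equation}
No moment of $\sigma$ is needed here. Indeed $\partial_\tau-\xi\cdot\nabla$ is
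$(R/\dot R)\partial_t$ at fixed $x$, and in the original variables the flux $bu$
is integrable.

The rescaled kinetic energy and dissipation are
\[
K=\frac\eps2\int\sigma|w|^2,\qquad
\cD(w)=\langle\cL w,w\rangle=\|\dv w\|_2^2+\frac\mu\nu\|\nabla Pw\|_2^2,
\]
where $P$ is the projection on divergence free fields. Thus $\cD(w)$ is
comparable to $\|\nabla w\|_2^2$. We have
\begin{equation}\label{Eres}
E=\nu\dot RR^{d-1}\Bigl(K+\frac d{\gamma-1}\int\sigma^\gamma\Bigr),
\end{equation}
and the prefactor is a constant multiple of $e^{-d(\gamma-1)\tau}$. Hence (EI)
is equivalent to
\begin{equation}\label{REI}
\frac d{d\tau}\Bigl(K+\frac d{\gamma-1}\int\sigma^\gamma\Bigr)+\cD(w)
\le d(\gamma-1)K+d^2\int\sigma^\gamma .
\end{equation}

Let $q=\min(\gamma,d)$, and define $r\in[d,\infty)$ by $1/q+1/r=2/d$. The size
of the inertial terms is measured by
\[
\delta(\tau)=\eps(\tau)\bigl(1+\|\sigma(\tau)\|_q\bigr).
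\]
Since $\|\rho\|_q$ is bounded, $\|\sigma\|_q\le CR^{d-d/q}\le CR^{d-1}$.
Together with the inequalities of H\"older and Sobolev, this yields
\begin{equation}\label{delta}
\delta\le Ce^{(1-d\gamma)\tau},\qquad
\eps\int\sigma|f|^2\le C\delta\|f\|_{2^*}^2,\qquad K\le C\delta\,\cD(w).
\end{equation}
The next lemma, which does not use (EI), says that $w$ may be replaced by
$d\,\GD\sigma^\gamma$ when it is tested against quantities carried by the gas.

\begin{lemma}\label{flux}
Let $H(\tau,\xi)$ be a scalar or a vector field which satisfies, on some time
interval and componentwise,
\[
(\partial_\tau-\xi\cdot\nabla)H+\dv(Hw)=S,
\]
\[
|H|\le A\min(\sigma,1),\qquad |S|\le A\min(\sigma,1)(1+|w|+|\dv w|).
\]
Then, in the scalar and in the vector case respectively,
\[
\int H\,(d\sigma^\gamma-\dv w)=\frac{dJ}{d\tau}+Z,\qquad
\int H\cdot(d\,\GD\sigma^\gamma-w)=\frac{dJ}{d\tau}+Z
\]
in the sense of distributions, with functions $J,Z$ of $\tau$ such that
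\[
|J|\le CA(\delta K)^{1/2},\qquad |J|+|Z|\le CA\,\delta\,(1+\cD(w)).
\]
\end{lemma}

\begin{proof}
Set $\cK=\GD$, $j=1$ in the scalar case, and $\cK=\cL^{-1}$, $j=2$ in the vector
case. The kernel of $\cK$ is smooth away from $0$ and homogeneous of degree
$j-d$. For $\Phi=\cK H$, homogeneity gives
\[
\Psi:=(\partial_\tau-\xi\cdot\nabla)\Phi=-j\Phi+\cK S-\cK\dv(Hw).
\]
The function $\min(\sigma,1)$ is bounded in every $L^p$, $1\le p\le\infty$, so
\[
\|S\|_2+\|S\|_{2d/(d+2)}+\|Hw\|_2+\|Hw\|_{2^*}\le CA(1+\|\nabla w\|_2).
\]
The Calder\'on-Zygmund and Hardy-Littlewood-Sobolev inequalities, and the bound
on $H$ in $L^1\cap L^\infty$, now give
\[
\|\Phi\|_\infty+\|\dv\Phi\|_\infty+\|\Phi\|_{2^*}+\|\nabla\Phi\|_2
+\|\nabla\Phi\|_r\le CA,
\]
\[
\|\Psi\|_{2^*}\le CA(1+\|\nabla w\|_2).
\]
On the other hand $\rho u\in L^\infty_tL^{2d/(d+2)}_x$,
$\rho u\otimes u\in L^1_tL^{r/(r-1)}_x\cap L^\infty_tL^1_x$ and
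$\rho^\gamma\in L^\infty_tL^1_x$. So $\Phi$ can be used as a test function in
the momentum equation, after mollification and cut-off in the original
variables. In the pressure term the limit is taken by dominated convergence.
With $J=\eps\int\sigma w\cdot\Phi$ and $\kappa+1-d\gamma=d-1$, we obtain
\[
d\int\sigma^\gamma\dv\Phi-\langle\cL w,\Phi\rangle
=\frac{dJ}{d\tau}+(d-1)J-\eps\int\sigma w\cdot(\Psi+w\cdot\nabla\Phi).
\]
As $\cL=-\Delta$ on gradients, the left side is the integral in the statement.
The bounds on $J$ and on the term containing $\Psi$ follow from the
Cauchy-Schwarz inequality and \eqref{delta}. The remaining term is at most
$\eps\|\sigma\|_q\|w\|_{2^*}^2\|\nabla\Phi\|_r\le CA\delta\,\cD(w)$.
\end{proof}

\section{Three Lyapunov functionals}

In this section and the next one, (EI) is assumed.

\subsection{The velocity}

The rescaled energy need not decrease, so we subtract the part of it which is
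governed by the continuity equation. Fix $\Lambda\ge4$ so large that
\[
\Lambda^\gamma>\Lambda+1,\qquad d(\gamma-1)(\Lambda-1)\ge\kappa+1 .
\]
Let $\Gamma$ be smooth, concave and nondecreasing, with $\Gamma(y)=y$ for
$y\le\Lambda$ and $\Gamma$ constant for $y\ge\Lambda+1$. Split the pressure and
the internal energy by setting
\[
h(s)=d\,\Gamma(s^\gamma),\qquad \pi(s)=d\,s^\gamma-h(s)\ge0,
\]
\[
F_1(s)=s\int_0^s\frac{h(y)}{y^2}\,dy,\qquad
F_2(s)=s\int_0^s\frac{\pi(y)}{y^2}\,dy .
\]
Then $F_1+F_2=d\,s^\gamma/(\gamma-1)$, the function $F_1$ is admissible,
$0\le F_1\le Cs$ and $sF_1'-F_1=h$. Since $\pi(s)/s^\gamma$ is nondecreasing,
$F_2\le\pi/(\gamma-1)$. Moreover $h\ge d\Lambda$ wherever $\pi>0$, and
$F_2(\Lambda)>0$. Consequently
\begin{equation}\label{F2}
(h-d)\pi\ge(\kappa+1)F_2,\qquad s^\gamma\le CF_2(s)\quad\mbox{for }s\ge\Lambda .
\end{equation}

By \eqref{renint}, $\frac d{d\tau}\int F_1(\sigma)=-\int h(\sigma)(\dv w-d)$.
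Subtracting this from \eqref{REI} and omitting the argument $\sigma$, we get
\[
\frac d{d\tau}\Bigl(K+\int F_2\Bigr)
\le-\cD(w)+\int h\dv w+d\int\pi+d(\gamma-1)K .
\]
Introduce the relative velocity
\[
v=w-\GD h(\sigma),\qquad \cD(v)=\cD(w)-2\int h\dv w+\int h^2 .
\]
By \eqref{ren}, Lemma \ref{flux} applies to $H=h(\sigma)$, and it gives
\[
-\cD(w)+\int h\dv w=-\cD(v)+\int h(h-\dv w)
=-\cD(v)-\int h\pi+\frac{dJ}{d\tau}+Z .
\]
The first functional is therefore
\[
L=K+\int F_2(\sigma)-J .
\]
Using \eqref{F2}, \eqref{delta}, the bounds on $J$ and $Z$, and
$\cD(w)\le2\cD(v)+C$, we arrive at
\begin{equation}\label{Lyap}
\frac{dL}{d\tau}+(\kappa+1)L+\cD(v)\le C\delta\,(1+\cD(v)),\qquad
L\ge\frac K2+\int F_2(\sigma)-C\delta .
\end{equation}

\begin{prop}\label{vel}
The norm $\|\sigma(\tau)\|_\gamma$ is bounded, and for almost every $\tau\ge0$,
\begin{equation}\label{velest}
K(\tau)+\int_{\{\sigma>\Lambda\}}\sigma(\tau)^\gamma
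+\int_\tau^\infty\|\nabla v\|_2^2\,d\tau'\le Ce^{-\kappa\tau}.
\end{equation}
The last two terms obey this bound for every $\tau$. In particular
\begin{equation}\label{velint}
\int_0^\infty e^{c\tau}\|\nabla v\|_2\,d\tau<\infty\qquad\mbox{for }c<\kappa/2 .
\end{equation}
\end{prop}

\begin{proof}
On bounded time intervals these quantities are controlled by (a). Since
$\delta\to0$, for large $\tau$ inequality \eqref{Lyap} implies
\begin{equation}\label{Lyap2}
\frac{dL}{d\tau}+(\kappa+1)L+\frac12\cD(v)\le C\delta .
\end{equation}
Hence $L$ is bounded above, and so are $\int F_2(\sigma)$ and $\int\sigma^\gamma$.
It follows that $\delta\le Ce^{-\kappa\tau}$. Inserting this into \eqref{Lyap2}
and into the lower bound for $L$, we find $|L|\le Ce^{-\kappa\tau}$. This
controls the first two terms of \eqref{velest}, and integration of \eqref{Lyap2}
controls the third. The bounds on $\sigma$ extend to all $\tau$ by continuity in
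$L^1$ and Fatou's lemma. Finally, \eqref{velint} follows from the Cauchy-Schwarz
inequality on unit intervals.
\end{proof}

\subsection{The values of the density}

We now know that $\dv w=h(\sigma)+\dv v$ with $v$ small. In the rescaled
variables the gas thus expands where $\sigma>1$ and contracts where $\sigma<1$.
We measure the distance of $\sigma$ from the values $0$ and $1$ by
\[
N(\tau)=\int\sigma\min(1,|\sigma-1|).
\]
Fix $\alpha\in(0,1)$ with $d\alpha<\kappa/2$. Let $z$ be smooth and nonincreasing
on $(0,\infty)$, equal to $s^{-\alpha}-1$ for $s\le\Lambda$ and constant for
$s\ge\Lambda+1$. Then $\min(1,|z(s)|)$ is comparable to $\min(1,|s-1|)$. Let
$\Theta$ be smooth and even, with $\Theta(0)=0$, $0\le\Theta'\le1$ on $[0,1]$ and
$\Theta'=0$ on $[1,\infty)$. For $0\le\tau\le T$ put
\[
\theta(\tau)=e^{-d\alpha(T-\tau)},\qquad
\varphi(\tau,s)=\Theta\bigl(\theta(\tau)z(s)\bigr).
\]
The second functional is $\int\sigma\varphi(\tau,\sigma)$. As $s\varphi$ is
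admissible, \eqref{renint} reads
\begin{equation}\label{phi}
\frac d{d\tau}\int\sigma\varphi
=\int\sigma\bigl[\varphi_\tau-\sigma\varphi_s\,(h-d)\bigr]
-\int\sigma^2\varphi_s\,(\dv w-h).
\end{equation}
For $s>\Lambda$ the bracket is at most $C\theta$. For $s\le\Lambda$ it equals
\begin{equation}\label{sign}
\alpha\,\theta\,\Theta'(\theta z)\,s^{-\alpha}\bigl(h(s)-d\,s^\alpha\bigr)\le0 .
\end{equation}
To check the sign, note that $z\ge0$ and $h=d\,s^\gamma\le d\,s^\alpha$ if
$s\le1$, while $z\le0$ and $h\ge d\min(s^\gamma,\Lambda)\ge d\,s^\alpha$ if
$1\le s\le\Lambda$.

\begin{prop}\label{dens}
$N(\tau)\to0$ as $\tau\to\infty$. If $\rho_0^{1-\alpha}\in L^1$, then
$N(\tau)\le Ce^{-d\alpha\tau}$.
\end{prop}

\begin{proof}
Let $n(\tau)=\int\sigma\min(1,\theta|z(\sigma)|)$. The function
$\sigma^2\varphi_s$ vanishes outside the set
$G=\{0<\sigma\le\Lambda+1,\ \theta|z(\sigma)|\le1\}$. On $G$ it is bounded in
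modulus by $C\theta\sigma^{1-\alpha}$, hence both by $C\theta$ and by
$C\theta\sigma(1+|z(\sigma)|)$. Thus
\[
\|\sigma^2\varphi_s\|_2^2\le C\theta(\theta+n)\le C(\theta+n)^2,
\]
uniformly in $\Theta$ and $T$. We integrate \eqref{phi}, use \eqref{sign} and
\eqref{velest}, and let $\Theta(y)$ tend uniformly to $\min(1,|y|)$. The result is
\[
n(\tau)\le n(0)+C\int_0^\tau
\bigl(\theta e^{-\kappa\tau'}+(\theta+n)\|\nabla v\|_2\bigr)\,d\tau' .
\]
Gronwall's lemma and \eqref{velint} give
$N(T)\le Cn(T)\le C(n(0)+e^{-d\alpha T})$. Here
\[
n(0)=\int\sigma(0)\min\bigl(1,e^{-d\alpha T}|z(\sigma(0))|\bigr)
\]
tends to $0$ as $T\to\infty$, by dominated convergence. It is also bounded by
$Ce^{-d\alpha T}\int(\rho_0+\rho_0^{1-\alpha})$.
\end{proof}

\subsection{The shape}

Put $\ts=\min(\sigma,1)$. The mass flux can be written as
\begin{equation}\label{dec}
\sigma w=d\,\ts\,\GD\ts+\omega+\sigma v,\qquad
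\omega=(\sigma-\ts)\GD h(\sigma)+\ts\,\GD(h(\sigma)-d\ts).
\end{equation}
Convolution with $|\xi|^{1-d}$ maps $L^1\cap L^\infty$ to $L^\infty$. Also
$\|\sigma-\ts\|_1\le N$ and $\|h(\sigma)-d\ts\|_1\le CN$. With Fubini's theorem
and Proposition \ref{vel}, we deduce
\begin{equation}\label{omega}
|\omega|\le C\sigma,\qquad\|\omega\|_1\le CN,\qquad
\int\sigma|v|^2\le C\|\nabla v\|_2^2 .
\end{equation}

The third functional is a second moment, truncated if necessary. Let
$X_0(\xi)=|\xi|^2$ and $X_1(\xi)=\psi(|\xi|^2)$, where $\psi$ is smooth, concave
and nondecreasing, $\psi(y)=y$ for $y\le4$, and $\psi$ is constant for $y\ge9$.
Both weights satisfy $D^2X\le2\,\mathrm{Id}$. For either of them set
\[
\chi(\tau,\xi)=X(e^{\tau-T}\xi),\qquad I_B=\int_B|\xi|^2 .
\]
Symmetrizing the kernel, we find
\begin{align}
d\int\ts\,\nabla\chi\cdot\GD\ts
&=\frac1{2m}\iint\ts(\xi)\ts(\eta)\,
\frac{(\nabla\chi(\xi)-\nabla\chi(\eta))\cdot(\xi-\eta)}{|\xi-\eta|^d}\,d\xi\,d\eta
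\nonumber\\
&\le\frac{e^{2(\tau-T)}}m\iint\frac{\ts(\xi)\ts(\eta)}{|\xi-\eta|^{d-2}}\,d\xi\,d\eta
\le2I_B\,e^{2(\tau-T)} .\label{riesz}
\end{align}
For the last step recall that $0\le\ts\le1$ and $\int\ts\le m$. By Riesz's
rearrangement inequality, followed by the bathtub principle in each factor
\cite[Theorems 3.7 and 1.14]{LL}, the double integral does not decrease when
$\ts$ is replaced by $\un_B$. Its value is then $2mI_B$. This is seen from the
first line of \eqref{riesz} with $\chi=|\xi|^2$, because $d\,\GD\un_B=\xi$ in $B$.

In the original variables $\chi$ does not depend on time, so
$\frac d{d\tau}\int\sigma\chi=\int\sigma w\cdot\nabla\chi$. For $X=X_0$ we assume
$\int|x|^2\rho_0\,dx<\infty$. The second moment then stays finite and the identity
follows by truncation, as the kinetic energy is bounded. Together with
\eqref{dec} and \eqref{riesz}, this proves the first assertion below.

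\begin{prop}\label{shape}
For both weights,
\begin{equation}\label{mom}
\frac d{d\tau}\int\sigma\chi\le2I_B\,e^{2(\tau-T)}
+\int(|\omega|+\sigma|v|)\,|\nabla\chi| .
\end{equation}
Moreover, the quantity $Q_X=\int\sigma X-I_B+2N$ satisfies
\begin{equation}\label{coer}
\int|\sigma-\un_B|\,|X-1|\le Q_X,\qquad
\|\sigma-\un_B\|_1\le N+CQ_X^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
For \eqref{coer} we only use $\sigma\ge0$ and $\int\sigma=m$. We have
$\int\sigma X-I_B=\int(\sigma-\un_B)(X-1)$. The negative part of this integrand
is at most $(\sigma-1)_+$, whose integral is at most $N$. This is the first
inequality. For $0<a\le1$ the set $\{|X-1|<a\}$ has measure at most $Ca$, and
$|\sigma-\un_B|\le1+(\sigma-1)_+$. Hence $\|\sigma-\un_B\|_1\le N+Ca+Q_X/a$.
If $Q_X\le1$ we optimize in $a$. Otherwise we use $\|\sigma-\un_B\|_1\le2m$.
\end{proof}

\section{Asymptotic profile, decay rates}

We return to the original variables. Statements about the energy are understood
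outside a null set of times.

\begin{thm}\label{main}
Let $d\ge3$, $\gamma>d/2$, and let $(\rho,u)$ be a weak solution of (NS) of mass
$M$ which satisfies (EI). Let $(\rho_\infty,u_\infty)$ be given by
\eqref{profile}. Then, as $t\to\infty$,
\begin{equation}\label{Lp}
\frac{\|\rho(t)-\rho_\infty(t)\|_p}{\|\rho_\infty(t)\|_p}\to0
\qquad\mbox{for }1\le p\le\gamma,
\end{equation}
\begin{equation}\label{En}
E(t)\sim\frac M{\gamma-1}\Bigl(\frac\nu{\gamma t}\Bigr)^{1-1/\gamma},\qquad
\int_t^\infty\|\nabla(u-u_\infty)\|_2^2\,dt'=o\bigl(t^{-1+1/\gamma}\bigr).
\end{equation}
The kinetic energy is $O(t^{-2+2/(d\gamma)})$.
\end{thm}

For comparison,
$\nu\int_t^\infty\|\nabla u_\infty\|_2^2\,dt'=M\bar\rho^{\,\gamma-1}/(\gamma-1)$
has the exact order $t^{-1+1/\gamma}$. So $u_\infty$ is the leading term of $u$.

\begin{proof}
Take $X=X_1$, so that $|\nabla\chi|\le Ce^{\tau-T}$. By \eqref{mom} and
\eqref{omega},
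\[
\int\sigma(T)X_1\le\int\sigma(0,\xi)X_1(e^{-T}\xi)+I_B
+C\int_0^Te^{\tau-T}\bigl(N+\|\nabla v\|_2\bigr)\,d\tau .
\]
As $T\to\infty$, the first term on the right tends to $0$ by dominated
convergence. The last one does so by Proposition \ref{dens} and \eqref{velint}.
Hence $Q_{X_1}\to0$, and $\sigma\to\un_B$ in $L^1$ by \eqref{coer}. Since
\[
\|\sigma-\un_B\|_\gamma^\gamma\le C\|\sigma-\un_B\|_1
+\int_{\{\sigma>\Lambda\}}\sigma^\gamma,
\]
\eqref{velest} gives convergence in $L^\gamma$, and \eqref{Lp} follows.

The bound on $K$ in \eqref{velest} means that $\int\sigma|w|^2\le C$, that is,
$\int\rho|u|^2dx\le C\dot R^2$. This is the assertion on the kinetic energy.
Combined with \eqref{Lp} for $p=\gamma$, it gives the equivalent of $E$. Finally,
$h$ is bounded and Lipschitz and $h(\un_B)=d\un_B$, so
\[
\|\nabla(w-w_\infty)\|_2^2\le2\|\nabla v\|_2^2+2\|h(\sigma)-d\un_B\|_2^2
\le2\|\nabla v\|_2^2+C\|\sigma-\un_B\|_1 .
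\]
The integral in \eqref{En} is a constant multiple of
$\int_\tau^\infty e^{-d(\gamma-1)\tau'}\|\nabla(w-w_\infty)\|_2^2\,d\tau'$. It is
therefore $o(R^{-d(\gamma-1)})=o(t^{-1+1/\gamma})$.
\end{proof}

A rate of convergence requires some decay of the initial density.

\begin{thm}\label{rate}
In the situation of Theorem \ref{main}, assume that
\begin{equation}\label{loc}
\int\bigl(|x|^2\rho_0+\rho_0^\beta\bigr)\,dx<\infty
\quad\mbox{for some }0<\beta<1-\frac2d .
\end{equation}
Then
\[
\|\rho(t)-\rho_\infty(t)\|_1\le C(1+t)^{-1/(d\gamma)}\qquad\mbox{for all }t\ge0 .
\]
\end{thm}

\begin{proof}
As $\kappa>4$, we can choose $\alpha\le1-\beta$ with $2<d\alpha<\kappa/2$. Then
$\rho_0^{1-\alpha}\le\rho_0+\rho_0^\beta$ is integrable, and
$N\le Ce^{-d\alpha\tau}$. Let $Q=Q_{X_0}$. By \eqref{coer},
$\int_{|\xi|>2}\sigma|\xi|^2\le\frac43Q$. Splitting the integrals at $|\xi|=2$ and
using \eqref{omega}, we get
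\[
\int|\xi||\omega|\le CN+C(NQ)^{1/2},\qquad
\int|\xi|\sigma|v|\le C(1+Q^{1/2})\|\nabla v\|_2 .
\]
Now integrate \eqref{mom} with $X=X_0$ and $T=0$, that is, with
$\chi=e^{2\tau}|\xi|^2$. The function $e^{2\tau}N$ is bounded and
$e^{2\tau}(N+\|\nabla v\|_2)$ is integrable. So $Y=e^{2\tau}Q$ satisfies
\[
Y(\tau)\le C+C\int_0^\tau e^{\tau'}\bigl(N^{1/2}+\|\nabla v\|_2\bigr)\,Y^{1/2}\,d\tau' .
\]
The coefficient of $Y^{1/2}$ is integrable on $(0,\infty)$, hence $Y$ is bounded.
By \eqref{coer}, $\|\sigma-\un_B\|_1\le Ce^{-\tau}=C/R(t)$.
\end{proof}

\begin{rem}
By H\"older's inequality, \eqref{loc} holds if $\rho_0$ has a finite moment of
some order larger than $2^*$. This covers all compactly supported $\rho_0$.

The rate cannot be improved. The translate of a solution by $x_0$ is again a
solution, and for large $t$ we have
$\|\rho_\infty(t,\cdot-x_0)-\rho_\infty(t)\|_1\ge c|x_0|/R(t)$ with $c=c(d,M)>0$.
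If $|x_0|$ is large, the translate therefore stays at a distance at least
$1/R(t)$ from $\rho_\infty(t)$ for all large $t$.
\end{rem}

\section{Solutions without the differential energy inequality}

Without (EI) we lose Proposition \ref{vel}, but Lemma \ref{flux} is still
sufficient for the density. By (a) and \eqref{Eres},
\[
K\le Ce^{d(\gamma-1)\tau},\qquad
\int_0^\infty e^{-d(\gamma-1)\tau}\cD(w)\,d\tau<\infty .
\]
In view of \eqref{delta}, both $\delta K$ and $\int_\tau^\infty\delta(1+\cD(w))$
are then $O(e^{(1-d)\tau})$. Consequently:
\begin{equation}\label{small}
\begin{array}{c}
\mbox{the left sides in Lemma \ref{flux}, integrated over any interval $[\tau_0,T]$,}\\
\mbox{are bounded in modulus by $CAe^{-\tau_0}$.}
\end{array}
\end{equation}

\begin{thm}\label{weak}
Let $d\ge3$ and $\gamma>d/2$. Every weak solution of (NS) satisfies
$\|\rho(t)-\rho_\infty(t)\|_1\to0$ as $t\to\infty$.
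\end{thm}

\begin{proof}
\emph{Large densities.} Let $b$ be smooth and concave, with $b(s)=s$ for $s\le2$
and $b(s)=3$ for $s\ge4$. Then $k=b-sb'$ is nonnegative, vanishes for $s\le2$ and
equals $3$ for $s\ge4$. By \eqref{renint},
$\frac d{d\tau}\int b(\sigma)=\int k(\sigma)(\dv w-d)$. We have
$0\le\int b(\sigma)\le m$, so \eqref{small} with $H=k(\sigma)$ shows that
$\int k(\sigma)(\sigma^\gamma-1)$ is integrable in time. Hence
\[
\Pi(\tau):=\int k(\sigma)\sigma^\gamma\in L^1(0,\infty),\qquad
\int_{\{\sigma\ge4\}}\sigma^\gamma\le\Pi .
\]

\emph{Values of the density.} Formulas \eqref{phi} and \eqref{sign} remain true
with $d\,s^\gamma$ in place of $h(s)$, and the bracket is still bounded for
$s>\Lambda$. Fix $\Theta$ and let $g=s^2\varphi_s$. On the support of
$\Theta'(\theta z)$ the quantity $\theta s^{-\alpha}$ is bounded, and $g=0$ for
$s\ge\Lambda+1$. Thus $|g|+|sg_s|+|g_\tau|\le C_\Theta\min(s,1)$, uniformly in $T$.
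By \eqref{ren}, we may apply \eqref{small} to $H=g(\tau,\sigma)$. This yields
\[
\int\sigma(T)\,\Theta\bigl(z(\sigma(T))\bigr)\le
\int\sigma(\tau_0)\,\varphi(\tau_0,\sigma(\tau_0))
+C\int_{\tau_0}^\infty\Pi\,d\tau+C_\Theta e^{-\tau_0}.
\]
Let first $T\to\infty$, which removes the first term on the right, and then
$\tau_0\to\infty$. As $\Theta(y)$ can be taken uniformly close to $\min(1,|y|)$,
we conclude that $N\to0$.

\emph{Shape.} Let $\chi=X_1(e^{\tau-T}\xi)$ with $\tau\le T$. By \eqref{ren},
\[
\frac d{d\tau}\int b(\sigma)\chi
=\int b(\sigma)\,w\cdot\nabla\chi+\int\chi\,k(\sigma)(\dv w-d).
\]
The functions $\chi$, $\nabla\chi$, $D^2\chi$ are bounded uniformly in $T$. The
operator $\partial_\tau-\xi\cdot\nabla$ annihilates $\chi$ and leaves $\nabla\chi$
unchanged. So \eqref{small} applies to $H=b(\sigma)\nabla\chi$ and to
$H=\chi k(\sigma)$, and
\[
\Bigl[\int b(\sigma)\chi\Bigr]_{\tau_0}^T\le
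d\int_{\tau_0}^T\!\!\int b(\sigma)\nabla\chi\cdot\GD\sigma^\gamma\,d\tau
+C\int_{\tau_0}^\infty\Pi\,d\tau+Ce^{-\tau_0}.
\]
We have $\|\sigma^\gamma-\ts\|_1\le CN+\Pi$ and $\ts\le b(\sigma)\le\sigma$. As in
\eqref{omega}, replacing first $\sigma^\gamma$ and then $b(\sigma)$ by $\ts$
changes the inner integral by at most $Ce^{\tau-T}(N+\Pi)$. We then use
\eqref{riesz}, and let $T\to\infty$ and $\tau_0\to\infty$ in this order. The
outcome is $\limsup_{T\to\infty}\int b(\sigma(T))X_1\le I_B$. Since
$\|\sigma-b(\sigma)\|_1\le N$, it follows that $Q_{X_1}\to0$, and \eqref{coer}
completes the proof.
\end{proof}

\begin{rem}\label{exist}
Strong solutions, such as those of \cite{LX}, satisfy (EI) with equality. We
outline why the weak solutions built by exhaustion satisfy it too; none of the
proofs in this paper depends on this.

The solutions $(\rho_n,u_n)$ of \cite{FNP,F} in the balls of radius $n$ satisfy
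(EI). It passes to the limit if no energy escapes to infinity during a bounded
time interval $[0,T]$. No mass escapes, because $\rho_nu_n$ is bounded in
$L^\infty_tL^1_x$. By interpolation the tails of $\rho_n$ are then small in
$L^{d/2}$, which handles the kinetic energy. For the internal energy it is enough
to know that $\int_0^T\!\int_{\{\rho_n>a\}}\rho_n^\gamma\le C_Ta^{-1/r}$ for
$a\ge1$. This is the usual pressure estimate. One argues as in Lemma \ref{flux},
with a smoothed indicator of $\{\rho_n>a\}$ as $H$ and with Bogovskii's operator
in place of $\GD$. The support of $H$ has measure $O(1/a)$, and the relevant
operator norms are independent of $n$ by scaling.
\end{rem}

\section{The two-dimensional system}

Let $d=2$ and $\gamma>1$, so that $\kappa=2\gamma$. In (a), the condition on $u$
is replaced by $u\in L^2_{\rm loc}$ and $\nabla u\in L^2((0,\infty)\times\R^2)$.
Gradients of dilated cut-off functions are now bounded in $L^2$, and testing with
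them shows that the momentum $\int\rho u\,dx$ is constant. After a Galilean
transformation it vanishes. We assume $\int|x|^2\rho_0\,dx<\infty$, and replace
Sobolev's inequality by the following estimate.

\begin{lemma}\label{poinc}
Let $\nabla f\in L^2(\R^2)$, $\langle f\rangle=\frac1m\int\sigma f$ and
$1\le p<\infty$. Then
\[
\Bigl(\int\sigma|f-\langle f\rangle|^p\Bigr)^{1/p}\le C_p(1+\tau)\|\nabla f\|_2 .
\]
\end{lemma}

\begin{proof}
Assume $\|\nabla f\|_2=1$, so that $f$ is bounded in BMO. Let $f_B$ be its mean
over $B$ and let $g=c|f-f_B|$. For small $c$, the John-Nirenberg inequality on
the balls of radius $2^j$ gives $\int e^g(1+|\xi|)^{-3}\le C$. Put
$y=\sigma(1+|\xi|)^3$. Distinguishing the cases $e^{g/2}\le y$ and $e^{g/2}>y$, we
see that
\[
\sigma g^p\le2^p\sigma(\log_+y)^p+C_pe^g(1+|\xi|)^{-3}.
\]
The energy bound gives $\int\rho|x|^2dx\le C(1+t)^2$, and so
$\int(\sigma^\gamma+\sigma|\xi|^2)\le Ce^{C\tau}$. Hence there are $a,A>0$ with
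$\int\sigma\,(ye^{-A\tau})^a\le C$. Since
$\log_+y\le A\tau+\log_+(ye^{-A\tau})$, we get $\int\sigma g^p\le C_p(1+\tau)^p$.
The case $p=1$ bounds $|\langle f\rangle-f_B|$, and the lemma follows.
\end{proof}

\begin{thm}
Let $d=2$ and $\gamma>1$. Let $(\rho,u)$ be a weak solution which satisfies (EI),
has zero momentum, and is such that $\int|x|^2\rho_0\,dx<\infty$. Then \eqref{Lp}
and \eqref{En} hold.
\end{thm}

\begin{proof}
We revisit the steps at which Sobolev's inequality was used. Let
\[
q=\min(\gamma,2),\qquad r=\frac{2q}{q-1},\qquad
\delta=\eps(1+\tau)^2(1+\|\sigma\|_q).
\]
As before $\delta\to0$. Since $\langle w\rangle=0$, Lemma \ref{poinc} gives
$K\le C\delta\,\cD(w)$.

Lemma \ref{flux} is needed only for $H=h(\sigma)$, in which case
$|S|\le C\min(\sigma,1)(1+|\dv w|)$. Now $\Phi$ is bounded in $L^r\cap L^\infty$
and $\nabla\Phi$ in $L^2\cap L^r$. By Lemma \ref{poinc},
\[
\|\Psi\|_r\le C\bigl(1+\|S\|_{2r/(r+2)}+\|Hw\|_r\bigr)
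\le C\bigl(1+(1+\tau)\|\nabla w\|_2\bigr).
\]
Therefore $|J|\le C(\eps K)^{1/2}$, and
$\eps\int\sigma|w|(|\Psi|+|w||\nabla\Phi|)$ is at most
\[
\eps\|\sigma\|_q^{1/2}\Bigl[\Bigl(\int\sigma|w|^2\Bigr)^{1/2}\|\Psi\|_r
+\Bigl(\int\sigma|w|^4\Bigr)^{1/2}\|\nabla\Phi\|_r\Bigr]
\le C\delta\,(1+\cD(w)).
\]
These estimates also justify the use of $\Phi$ as a test function. Thus
\eqref{Lyap} holds, and Proposition \ref{vel} follows with
$C(1+\tau)^2e^{-\kappa\tau}$ on the right of \eqref{velest}. The extra factor
affects neither \eqref{velint} nor Proposition \ref{dens}.

In \eqref{riesz} the double integral is simply $(\int\ts)^2\le m^2=2mI_B$. It
remains to replace the last bound in \eqref{omega}. We have $\int\sigma w=0$, and
$\int\ts\,\GD\ts=0$ because the kernel is odd. So \eqref{dec} gives
$m\langle v\rangle=-\int\omega$, and Lemma \ref{poinc} yields
\[
\int\sigma|v|\le CN+C(1+\tau)\|\nabla v\|_2 .
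\]
With this bound and $K\to0$, the proof of \eqref{Lp} and \eqref{En} in Section 5
applies unchanged.
\end{proof}

We have not obtained the rate of Theorem \ref{rate} for $d=2$, nor for solutions
which fail to satisfy (EI).

\end{document}
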